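\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{terminology}[theorem]{Terminology}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\torH}{\mathring{H}}
\newcommand{\barH}{\bar{H}}
\newcommand{\coh}[1]{\widehat{G}_{#1\text{-cohom}}}

\title[Unitary cohomology at the critical exponent]{On the Unitary Cohomology of Rank-One Lattices at the Critical Exponent}
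\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in $G=\SO^\circ(n,1)$, $n\ge3$, or $G=\SU(n,1)$, $n\ge2$, and let $\delta$ be its critical exponent. Shalom proved that a unitary representation of $\Gamma$ with non-zero first cohomology cannot be strongly $L^p$ for $p<\delta$. He asked whether an irreducible one which is strongly $L^\delta$ must extend to $G$. We prove that it must, for uniform and non-uniform lattices alike. The main step is a Frobenius reciprocity theorem for unitary induction from a lattice in any simple Lie group of rank one. It applies when the representation of the lattice decays at least as fast as the representation of the ambient group, and it also gives rigidity of cohomological representations in higher degrees.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we answer a question of Shalom on the unitary cohomology of real and complex hyperbolic lattices. Let $G$ be a rank-$1$ group and let $\delta$ be the volume entropy of its symmetric space (see Terminology~\ref{term}). We say that $G$ is \emph{of real or complex type} if it is locally isomorphic to $\SO(n,1)$ with $n\ge3$, where $\delta=n-1$, or to $\SU(n,1)$ with $n\ge2$, where $\delta=2n$. A unitary representation is \emph{strongly $L^p$} if it has a dense subspace whose matrix coefficients lie in $L^q$ for every $q>p$.

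Write $\coh{q}$ for the finite set of irreducible unitary representations $\sigma$ of $G$ with $H^q(G;\sigma)\neq0$. The set $\coh{1}$ has one element in the real case and two in the complex case. Shalom \cite{Sh} showed that $\delta$ is the smallest $p$ for which a lattice in such a group has a strongly $L^p$ representation with non-zero first cohomology. The members of $\coh{1}$, restricted to the lattice, attain this bound. He asked whether anything else does.

\begin{question}[Shalom \cite{Sh}]\label{q:shalom}
Let $\Gamma$ be a lattice in $G=\SO(n,1)$ or $\SU(n,1)$. Let $\pi$ be an irreducible unitary representation of $\Gamma$ which is strongly $L^\delta$ and has $H^1(\Gamma;\pi)\ne0$. Must $\pi$ be the restriction of a representation of $G$?
\end{question}

Shalom pointed out that a positive answer would come close to a proof of Mostow rigidity by representation theory. To our knowledge the question has not been answered for any lattice in a group of real or complex type. We answer it for all of them, and irreducibility is not needed.

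\begin{mainthm}\label{intro:shalom}
Let $G$ be of real or complex type, let $\Gamma<G$ be a lattice, and let $\pi$ be a unitary representation of $\Gamma$ which is strongly $L^\delta$. Then the map
\[
\bigoplus_{\sigma\in\coh{1}}\Hom_\Gamma(\sigma,\pi)\otimes H^1(G;\sigma)\longrightarrow H^1(\Gamma;\pi),\qquad S\otimes[b]\mapsto[S\circ b|_\Gamma],
\]
is bijective. If $\pi$ is irreducible and $H^1(\Gamma;\pi)\neq0$, then $\pi\cong\sigma|_\Gamma$ for some $\sigma\in\coh{1}$.
\end{mainthm}

\begin{remark}
The remaining cases of Question~\ref{q:shalom} are formal. If $G$ is locally isomorphic to $\SO(2,1)$ then $\delta=1$, and the question is vacuous, because an infinite discrete group has no square integrable irreducible representation. Suppose next that $\Gamma<\SO(n,1)$, $n\ge3$, is not contained in the identity component. Theorem~\ref{intro:shalom}, applied to a subgroup of index two, shows that $\pi$ is the restriction of one of the two extensions of $\sigma$ to $\SO(n,1)$.
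\end{remark}

\subsection{Frobenius reciprocity}
Cohomology of $\Gamma$ with coefficients in $\pi$ comes from copies of cohomological representations $\sigma$ inside the unitary induction $\Ind\pi=\Ind_\Gamma^G\pi$. Such a copy gives a $\Gamma$-map from the smooth vectors of $\sigma$ to $\pi$, but in general this map is unbounded. We show that it is bounded when $\pi$ decays as fast as $\sigma$.

We call $\pi$ \emph{$p$-tempered} if it is weakly contained in a strongly $L^p$ representation. For a non-trivial irreducible unitary representation $\sigma$ of $G$, let $p(\sigma)$ be the infimum of those $p\ge2$ for which its $K$-finite matrix coefficients lie in $L^p(G)$. Here $K$ is a maximal compact subgroup.

\begin{mainthm}\label{intro:frobenius}
Let $\Gamma$ be a lattice in a rank-$1$ group $G$. Let $\sigma$ be a non-trivial irreducible unitary representation of $G$ which is not in the discrete series, and let $\pi$ be a $p(\sigma)$-tempered unitary representation of $\Gamma$. Then the natural map
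\[
\Hom_\Gamma(\sigma,\pi)\longrightarrow\Hom_G(\sigma,\Ind\pi)
\]
is bijective, and every element of $\Hom_\Gamma(\sigma,\pi)$ is a scalar multiple of an isometry.
\end{mainthm}

Taking $\pi=\sigma|_\Gamma$, one recovers in rank one the theorem of Cowling and Steger \cite{CS} that $\sigma|_\Gamma$ is irreducible. Their work, and the related rigidity theorems of Bishop--Steger \cite{BiS} and Bader--Muchnik \cite{BM}, compare representations that are given in advance by a Lie group or by a boundary action. In Theorem~\ref{intro:frobenius} nothing is known about $\pi$ except its decay.

\subsection{Higher degrees and Mostow rigidity}
Bader, Glasner, Gorfine and Sauer \cite{BGGS} showed that for a semisimple group the Hausdorff cohomology $\barH^*$ is controlled by containment of cohomological representations, and the torsion $\torH^*$ (the closure of zero) by weak containment. They pass between $G$ and a countable group by means of \emph{cohomological witnesses}. These are dense subgroups which acquire no new cohomological representations in the weak closure of the dual of $G$. A rank-$1$ lattice usually has many more cohomological representations than $G$. The next theorem says that it behaves like a witness once decay is imposed.

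\begin{mainthm}\label{intro:higher}
Let $\Gamma$ be a uniform lattice in a rank-$1$ group $G$, and let $q\neq\frac12\dim G/K$. Let $\pi$ be a unitary representation of $\Gamma$ which is $p(\sigma)$-tempered for every non-trivial $\sigma\in\coh{q}$. Then
\[
\barH^q(\Gamma;\pi)\cong\bigoplus_{\sigma\in\coh{q}}\Hom_\Gamma(\sigma,\pi)\otimes H^q(G;\sigma).
\]
If $\torH^q(\Gamma;\pi)\ne0$ or $\torH^{q+1}(\Gamma;\pi)\neq0$, then $\pi$ weakly contains $\sigma|_\Gamma$ for some $\sigma\in\coh{q}$.
\end{mainthm}

For $G=\SO^\circ(n,1)$ and $1\le q<n/2$, the hypothesis is that $\pi$ is $\frac{n-1}{q}$-tempered.

We also carry out the application that Shalom had in mind.

\begin{mainthm}\label{intro:mostow}
Let $G$ and $G'$ be center-free groups of real or complex type, and let $\Gamma<G$ be a lattice. Let $\varrho\colon\Gamma\to G'$ be an injective homomorphism whose image is discrete, Zariski dense, and has critical exponent at most $\delta=\delta(G)$. Then $\varrho$ extends to an isomorphism $G\to G'$.
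\end{mainthm}

When $\varrho(\Gamma)$ is a lattice this is Mostow--Prasad rigidity, and for convex cocompact images see Bourdon \cite{Bo}. We include it to illustrate the strength of Theorem~\ref{intro:shalom}.

\subsection{The method}
We take from \cite{BGGS} the reduction of cohomology to containment and weak containment (Theorem~\ref{thm:BGGS}). Our argument also resembles the construction of witnesses, in that we induce to $G$ and show that $L^2_0(\Gamma\backslash G)$ contributes nothing. In \cite{BGGS} this is done with the spectral gap of an auxiliary simple factor. We have no such factor, and use decay in its place.

Given $T\colon\sigma\to\Ind\pi$, we prove that the pointwise inner products $\langle Tv(g),Tv'(g)\rangle$ are constant on $\Gamma\backslash G$. If $p(\sigma)>2$, weak containment gives operator norm bounds, by the spectral radius argument of Cowling--Haagerup--Howe \cite{CHH} in the $L^p$ form used by Samei--Wiersma \cite{SW}. These bounds force a boundary value of the inner product to be an integrable function, and ergodicity makes it constant. This last step resembles the end of Mostow's original proof. If $p(\sigma)=2$, we extend states from $C_r^*(\Gamma)$ to the crossed product with the boundary. Such boundary realizations were studied for free groups by Hebisch, Kuhn and Steger \cite{HKS}.

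\subsection{Structure of the paper}
Notation and quoted results are collected in \S\ref{sec:prelim}. Theorem~\ref{intro:frobenius} is proved in \S\ref{sec:nontemp} and \S\ref{sec:temp}. The other three theorems are deduced in \S\ref{sec:cohom}. Non-uniform lattices in $\PSL_2(\C)$ require an additional argument, which is given in \S\ref{sec:cusp}.

\section{Preliminaries and terminology}\label{sec:prelim}

Here we recall the principal series, unitary induction, and the results of \cite{BGGS} that we need. Hilbert spaces are separable, and $\Hom$ denotes bounded intertwiners.

\subsection{Rank-1 groups}
\begin{terminology}\label{term}
A \emph{rank-$1$ group} is a connected simple linear Lie group $G$ of real rank one. We fix a maximal compact subgroup $K$ and a minimal parabolic subgroup $P=MAN$. We write $A=\{a_t\}$, where $\operatorname{Ad}(a_t)$ acts on the Lie algebra of $N$ with eigenvalue $e^t$ and possibly also $e^{2t}$. The determinant of this action is $e^{\delta t}$. The symmetric space $X=G/K$ has base point $o$ and is scaled so that $d(o,a_to)=|t|$. We fix $w\in K$ with $wa_tw^{-1}=a_{-t}$.
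\end{terminology}

The space $G/P$ is the union of the point $P$ and the open cell $NwP/P$, and $G$ is transitive on pairs of distinct points. Let $(\tau,U)$ be a finite dimensional unitary representation of $M$ and let $\lambda\in\C$. We denote by $I(\tau,\lambda)$ the Fr\'echet space of smooth functions $f\colon G\to U$ with
\[
f(gma_tn)=e^{(\lambda-\delta)t}\tau(m)^{-1}f(g),
\]
on which $G$ acts by left translation. Using $n\mapsto f(nw)$, we identify the sections supported in the open cell with $C_c^\infty(N;U)$. For such a section put $f_t(n)=e^{\delta t}f(a_tna_{-t})$. A direct computation gives
\begin{equation}\label{eq:scale}
f_t=e^{\lambda t}\,a_{-t}f .
\end{equation}
We fix $\chi\in C_c^\infty(N)$ with $\int\chi=1$. Then $\chi_t$ is an approximate identity on $N$ as $t\to\infty$.

The next statement is the Langlands classification in rank one \cite[Chapter VIII]{Kn}, combined with the Casselman--Wallach theorem \cite[Chapter 11]{Wa}. When $p(\sigma)=2$, it says that $\sigma$ is a summand of a unitary principal series.

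\begin{theorem}\label{thm:langlands}
Let $\sigma$ be a non-trivial irreducible unitary representation of $G$ outside the discrete series. Then $p(\sigma)<\infty$, and there is a continuous $G$-map $I(\tau,\lambda)\to\sigma$ with dense image, for some $\tau$ and some $\lambda$ with $\re\lambda=\delta/p(\sigma)$.
\end{theorem}

If $G$ is of real or complex type, then each $\sigma\in\coh{1}$ is non-trivial, is not in the discrete series, has no $K$-fixed vector, and satisfies $p(\sigma)=\delta$ and $\dim H^1(G;\sigma)=1$. See \cite[VI.4]{BW} and \cite{Sh}.

\subsection{Induction}
Let $\Gamma<G$ be a lattice. Put $Y=\Gamma\backslash G$, and normalize Haar measure so that $Y$ has volume $1$. By the Howe--Moore theorem, neither $A$ nor $N$ has an eigenvector in $L^2_0(Y)$.

For a unitary representation $(\pi,V)$ of $\Gamma$, the space $\Ind\pi$ consists of the measurable $\xi\colon G\to V$ with $\xi(\gamma g)=\pi(\gamma)\xi(g)$ and $\|\xi(\cdot)\|\in L^2(Y)$. The group acts by $(R(h)\xi)(g)=\xi(gh)$. We use the letter $R$ also for right translation of functions on $G$ and on $Y$. Multiplication by $\varphi\in L^\infty(Y)$ is denoted $M_\varphi$. The pointwise inner product
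\[
\{\xi,\eta\}(\Gamma g)=\langle\xi(g),\eta(g)\rangle
\]
is a bounded, $G$-equivariant, sesquilinear map from $\Ind\pi\times\Ind\pi$ to $L^1(Y)$.

The map in Theorem~\ref{intro:frobenius} sends $S$ to $\widehat S$, where $(\widehat Sv)(g)=S\sigma(g)v$. It is clearly injective.

\begin{lemma}\label{lem:criterion}
Let $\sigma$ be irreducible and let $T\in\Hom_G(\sigma,\Ind\pi)$. Suppose that $\{Tv,Tv\}$ is constant for all $v$ in a dense subspace. Then $T=\widehat S$, where $S\in\Hom_\Gamma(\sigma,\pi)$ is a multiple of an isometry.
\end{lemma}

\begin{proof}
By continuity, $\{Tv,Tv\}=\|Tv\|^2$ almost everywhere for every $v$. If $v$ is a smooth vector then $Tv$ is a continuous function, so the equality holds everywhere. Hence $Sv=(Tv)(1)$ satisfies $\|Sv\|=\|Tv\|$. By Schur's lemma $S$ extends to a multiple of an isometry. Finally, $(Tv)(g)=S\sigma(g)v$, and taking $g\in\Gamma$ shows that $S$ is a $\Gamma$-map.
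\end{proof}

\subsection{Cohomology with unitary coefficients}
\begin{theorem}[\cite{BGGS}]\label{thm:BGGS}
Let $\Pi$ be a unitary representation of $G$, and let $\pi$ be a unitary representation of a uniform lattice $\Gamma<G$.
\begin{enumerate}
\item The natural map $\bigoplus_{\sigma\in\coh{q}}\Hom_G(\sigma,\Pi)\otimes H^q(G;\sigma)\to\barH^q(G;\Pi)$ is bijective.
\item If $\Pi$ does not weakly contain the trivial representation, then $\torH^1(G;\Pi)=0$.
\item If $\torH^q(\Gamma;\pi)\ne0$ or $\torH^{q+1}(\Gamma;\pi)\neq0$, then $\pi$ weakly contains a representation $\pi'$ with $\barH^q(\Gamma;\pi')\neq0$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are contained in Theorems 3 and 7 of \cite{BGGS}; part (2) goes back to Guichardet. Part (3) is established in the proof of Theorem 16 there.

\section{Non-tempered representations}\label{sec:nontemp}

In this section we prove the following statement, which is the core of Theorem~\ref{intro:frobenius} for $p(\sigma)>2$.

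\begin{proposition}\label{prop:nontemp}
Let $2<p<\infty$, let $\pi$ be $p$-tempered, and let $\re\lambda=\delta/p$. If $T\colon I(\tau,\lambda)\to\Ind\pi$ is a continuous $G$-map, then $\{Tf,Tf'\}$ is constant for all $f,f'$.
\end{proposition}

\subsection{Norm bounds from weak containment}
Let $D$ be a finite product of operators $M_\varphi$, with $\varphi\in L^\infty(Y)$, and $R(\mu)$, with $\mu$ a compactly supported complex measure on $G$. The same formula defines $D$ on $\Ind\pi$ and on each $L^q(G)$. We write $\|D\|_\pi$ and $\|D\|_q$ for the operator norms, and $q'$ for the exponent conjugate to $q$. The formal adjoint $D^*$ is again such a product, and $\|D^*\|_{q'}=\|D\|_q$.

\begin{lemma}\label{lem:transfer}
If $\pi$ is $p$-tempered and $2\le p<q<\infty$, then $\|D\|_\pi^2\le\|D\|_q\|D\|_{q'}$.
\end{lemma}

\begin{proof}
Put $c=\|D\|_q\|D\|_{q'}$. For a bounded, compactly supported function $f$ on $G$ and $v\in V$, define
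\[
[f,v](g)=\sum_{\gamma\in\Gamma}f(\gamma^{-1}g)\pi(\gamma)v .
\]
These vectors span a dense subspace of $\Ind\pi$, even if $v$ is restricted to a dense subspace of $V$. We have
\[
D[f,v]=[Df,v],\qquad \langle[f,v],\eta\rangle=\int_Gf(g)\langle v,\eta(g)\rangle\,dg .
\]

Assume first that $\pi$ is strongly $L^p$, and let $v$ satisfy $\langle v,\pi(\cdot)v\rangle\in\ell^q(\Gamma)$. The number of non-zero terms in the sum defining $[f,v](g)$ is bounded independently of $g$. Hence $g\mapsto\langle v,[f,v](g)\rangle$ lies in $L^q(G)$. By H\"older's inequality,
\[
\langle(D^*D)^k[f,v],[f,v]\rangle\le C\,\|(D^*D)^kf\|_{L^{q'}}\le C'c^k\qquad(k\ge1).
\]
So $[f,v]$ lies in the spectral subspace of $D^*D$ for the interval $[0,c]$. This subspace is therefore all of $\Ind\pi$.

For fixed $f_1,\dots,f_j$, the inequality $\|D\sum_i[f_i,v_i]\|^2\le c\|\sum_i[f_i,v_i]\|^2$ for all $v_i$ says that a certain $j\times j$ matrix over $\C[\Gamma]$ is positive in $\pi$. Positivity passes to weakly contained representations, and the general case follows.
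\end{proof}

\begin{lemma}\label{lem:UI}
Let $2<p<\infty$, let $\pi$ be $p$-tempered, and let $\xi,\eta$ be smooth vectors of $\Ind\pi$. Then the functions
\[
e^{\delta t/p}\{R(a_t)\xi,\eta\},\qquad t\ge0,
\]
are bounded in $L^1(Y)$ and uniformly integrable.
\end{lemma}

\begin{proof}
By the Dixmier--Malliavin theorem \cite{DM}, we may assume that $\xi=R(\alpha)\xi_0$ and $\eta=R(\alpha')\eta_0$, with $\alpha,\alpha'\in C_c^\infty(G)$ and $\xi_0,\eta_0\in\Ind\pi$. Let $E\subseteq Y$ be measurable and let $|\varphi|\le1_E$. Then
\[
\int_Y\varphi\,\{R(a_t)\xi,\eta\}=\langle D\xi_0,\eta_0\rangle,\qquad D=R(\alpha')^*M_\varphi R(a_t)R(\alpha).
\]
Choose a symmetric bi-$K$-invariant function $k\in C_c(G)$ dominating $|\alpha|$ and $|\alpha'|$. Then $|Df|\le R(k)R(a_t)R(k)|f|$ for functions $f$ on $G$.

Fix $r$ with $2<r<p$. By Herz's majorization principle \cite{Co}, averaging over spheres of radius $t$ has norm at most $C e^{-\delta t/r}$ on $L^r(X)$ and on $L^{r'}(X)$. Indeed, the norm is bounded by the spherical function with this decay rate, which has no polynomial factor because $r\neq2$. Thus
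\[
\|D\|_r,\ \|D\|_{r'}\le Ce^{-\delta t/r},\qquad \|D\|_\infty,\ \|D\|_1\le C,
\]
where the constants do not depend on $t$, $E$ or $\varphi$. For $q>p$, Riesz--Thorin interpolation gives $\|D\|_q,\|D\|_{q'}\le Ce^{-\delta t/q}$ with the same $C$. Applying Lemma~\ref{lem:transfer} and letting $q\downarrow p$, we get
\begin{equation}\label{eq:L1}
e^{\delta t/p}\,\big\|\{R(a_t)\xi,\eta\}\big\|_{L^1}\le C\|\xi_0\|\|\eta_0\| .
\end{equation}

By \eqref{eq:L1} and approximation, it suffices to prove uniform integrability when $\xi_0$ and $\eta_0$ are supported over a compact set $\Omega\subseteq Y$. We may then replace $D$ by $D_\Omega=M_{1_\Omega}DM_{1_\Omega}$, for which the bounds at $r$ and $r'$ still hold. The operator $R(k)$ is bounded from $L^1(Y)$ to $L^\infty(\Omega)$. Therefore
\begin{align*}
\|D_\Omega\|_\infty&\le C\sup_\Omega R(k)1_E\le C_\Omega\operatorname{vol}(E),\\
\|D_\Omega\|_1=\|D_\Omega^*\|_\infty&\le C\sup_\Omega R(k)R(a_{-t})1_E\le C_\Omega\operatorname{vol}(E).
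\end{align*}
Interpolating as before, we obtain
\[
e^{\delta t/p}\int_E\big|\{R(a_t)\xi,\eta\}\big|\le C'_\Omega\operatorname{vol}(E)^{1-r/p}\,\|\xi_0\|\|\eta_0\|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nontemp}}
Put
\[
\beta(f,f')=\{Tf,Tf'\}-\langle Tf,Tf'\rangle .
\]
This is a continuous, $G$-equivariant, sesquilinear map into the functions of mean zero in $L^1(Y)$. It satisfies $\|\beta(f,f')\|_{L^1}\le2\|Tf\|\|Tf'\|$. We have to show that $\beta=0$.

\medskip\noindent\textbf{Step I.} \emph{$\beta(f,f')=0$ if $f$ and $f'$ have disjoint supports in $G/P$.}

Let $\mathcal F$ be the set of functions $\varphi=R(\alpha)\varphi_0$ with $\alpha\in C_c^\infty(G)$ and $\varphi_0\in L^\infty(Y)$. It is $G$-invariant and separates the points of $L^1(Y)$. By the Schwartz kernel theorem, the form $\beta_\varphi=\int_Y\varphi\,\beta$ has a distribution kernel $k_\varphi$ on $G/P\times G/P$. Equivariance gives
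\[
\beta_\varphi(f,f')=\int_G\alpha(g)\,\beta_{\varphi_0}(g^{-1}f,g^{-1}f')\,dg .
\]
So $k_\varphi$ is the convolution of a distribution with $\alpha$. The complement of the diagonal is a single $G$-orbit, and hence $k_\varphi$ is smooth there.

Fix $u,u'\in U$, and put
\[
h_{s,t}=\beta\big(w^{-1}(\chi_su),\ \chi_tu'\big),\qquad s,t\ge0 .
\]
As $s,t\to\infty$, the two arguments concentrate at the distinct points $P$ and $wP$. In the trivializations given by the open cell and its translate by $w^{-1}$, it follows that
\begin{equation}\label{eq:limit}
\lim_{s,t\to\infty}\int_Y\varphi\,h_{s,t}=\langle k_\varphi(P,wP)u,u'\rangle\qquad(\varphi\in\mathcal F).
\end{equation}
On the other hand, put $f=w^{-1}(\chi u)$ and $f'=\chi u'$. By \eqref{eq:scale},
\begin{equation}\label{eq:hst}
h_{s,t}=e^{\lambda s+\bar\lambda t}\beta(a_sf,a_{-t}f')=e^{\lambda s+\bar\lambda t}R(a_{-t})\,\beta(a_{s+t}f,f').
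\end{equation}
The scalar has modulus $e^{\delta(s+t)/p}$, and the vectors $Tf$ and $Tf'$ are smooth. By Lemma~\ref{lem:UI} the family $h_{s,t}$ is bounded and uniformly integrable. By the Dunford--Pettis theorem it is relatively weakly compact in $L^1(Y)$. Together with \eqref{eq:limit}, this shows that $h_{s,t}$ converges weakly to a function $h\in L^1(Y)$ of mean zero.

By \eqref{eq:hst} we have $R(a_r)h_{s,t}=e^{(\bar\lambda-\lambda)r}h_{s+r,t-r}$, and so $R(a_r)h=e^{(\bar\lambda-\lambda)r}h$ for all $r\in\R$. Thus $|h|$ is $A$-invariant, hence constant. Then $h$ lies in $L^2_0(Y)$, where $A$ has no eigenvector. We conclude that $h=0$.

By \eqref{eq:limit}, $k_\varphi(P,wP)=0$ for all $\varphi\in\mathcal F$. Since $\mathcal F$ is $G$-invariant, every $k_\varphi$ vanishes on the whole complement of the diagonal. This proves Step I.

\medskip\noindent\textbf{Step II.} \emph{$\beta(f,f')=0$ for all $f,f'\in C_c^\infty(N;U)$.}

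For $n\in N$ and $t\ge0$, put $f^{n,t}(x)=f(x)\chi_t(n^{-1}x)$. Then $f=\int_Nf^{n,t}\,dn$, and the integrand vanishes for $n$ outside a compact set that does not depend on $t$. By \eqref{eq:scale},
\[
f^{n,t}=e^{\lambda t}\,na_{-t}F^{n,t},\qquad\text{where }F^{n,t}(x)=f(na_{-t}xa_t)\chi(x).
\]
The functions $F^{n,t}$ have supports in a fixed compact set, and their derivatives of each order are bounded uniformly in $n$ and $t\geq 0$. Since $T$ is continuous and $G$ acts unitarily on $\Ind\pi$, we get $\|Tf^{n,t}\|\le Ce^{\delta t/p}$. The same holds for $f'$. Now
\[
\beta(f,f')=\iint\beta\big(f^{n,t},(f')^{n',t}\big)\,dn\,dn' .
\]
By Step I the integrand vanishes unless $n^{-1}n'\in a_{-t}(\operatorname{supp}\chi)(\operatorname{supp}\chi)^{-1}a_t$, and this set has measure $O(e^{-\delta t})$. Hence
\[
\|\beta(f,f')\|_{L^1}\le C\,e^{2\delta t/p-\delta t}.
\]
Since $p>2$, the right-hand side tends to $0$ as $t\to\infty$.

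\medskip
Finally, let $f$ and $f'$ be arbitrary. By a partition of unity we may assume that some point of $G/P$ lies in neither support. After translating this point to $P$, Step II applies. \qed

\section{Tempered representations}\label{sec:temp}

Both Lemma~\ref{lem:UI} and Step II use $p>2$. For $p=2$ we realize $\pi$ on the boundary instead.

\begin{lemma}\label{lem:boundary}
A $2$-tempered representation $\pi$ of $\Gamma$ is contained in a unitary representation $\tilde\pi$ which carries a unital $*$-representation $\theta$ of $C(G/P)$ satisfying $\tilde\pi(\gamma)\theta(\psi)\tilde\pi(\gamma)^{-1}=\theta(\gamma\psi)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{CHH}, $\pi$ is weakly contained in the regular representation. We may assume that it is cyclic, so that it is the GNS representation of a state on $C_r^*(\Gamma)$. Extend this state to the algebra $C(G/P)\rtimes_r\Gamma$, which contains $C_r^*(\Gamma)$, and take the GNS representation of the extension.
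\end{proof}

\begin{proposition}\label{prop:temp}
Let $\pi$ be $2$-tempered and let $\re\lambda=\delta/2$. If $T\colon I(\tau,\lambda)\to\Ind\pi$ is a continuous $G$-map, then $\{Tf,Tf'\}$ is constant for all $f,f'$.
\end{proposition}

\begin{proof}
We may replace $\pi$ by $\tilde\pi$. The formula $(\Theta(\psi)\xi)(g)=\theta(g\psi)\xi(g)$ defines a system of imprimitivity on $\Ind\pi$, based on $G/P$, which commutes with all $M_\varphi$. We apply the imprimitivity theorem for covariant representations \cite{Ta}. It gives a unitary representation $(\kappa,W)$ of $P$, and a non-degenerate $P$-covariant representation $\zeta$ of $C_0(Y)$ on $W$, which induce $(R,M)$. Explicitly, $\Ind\pi$ is identified with the space of functions $\xi\colon G\to W$ with
\[
\xi(gma_tn)=e^{-\delta t/2}\kappa(ma_tn)^{-1}\xi(g),\qquad\|\xi\|^2=\int_K\|\xi(k)\|^2dk<\infty .
\]
Here $G$ acts by left translation, and $(M_\varphi\xi)(k)=\zeta(R(k)^{-1}\varphi)\xi(k)$.

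By the Sobolev embedding on $K$, each $Tf$ is a continuous function, and the map $Lf=(Tf)(1)$ is continuous for some $C^j$-norm. It satisfies
\begin{equation}\label{eq:L}
L(ma_tn\cdot f)=e^{\delta t/2}\kappa(ma_tn)Lf,\qquad (Tf)(g)=L(g^{-1}f).
\end{equation}
Let $W_0$ be the image of $L$. It is a $P$-invariant subspace of $W$.

\medskip\noindent\textbf{Step I.} \emph{$W_0$ is finite dimensional and $N$ acts on it trivially.}

Let $Q$ be the projection onto the orthogonal complement of $W^N$. It commutes with $P$. For $n\in N$ we have $a_{-t}na_t\to1$ as $t\to\infty$, so every weak limit point of $\kappa(a_t)x$ is $N$-invariant. Hence $\kappa(a_t)Q\to0$ weakly. Taking adjoints, also $\kappa(a_{-t})Q\to0$ weakly.

Let $\alpha\in C_c^\infty(N)$ and $u\in U$. Since $\alpha*\chi_t\to\alpha$ in $C_c^\infty(N)$, equations \eqref{eq:scale} and \eqref{eq:L} give
\begin{equation}\label{eq:approx}
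L(\alpha u)=\lim_{t\to\infty}\kappa(\alpha)L(\chi_tu)=\lim_{t\to\infty}e^{(\lambda-\delta/2)t}\kappa(\alpha)\kappa(a_{-t})L(\chi u).
\end{equation}
The scalar has modulus $1$, so $QL(\alpha u)=0$. In particular $L(\chi_tu)\in W^N$, and then \eqref{eq:approx} shows that $L(\alpha u)$ depends only on $(\int\alpha)u$. Thus $L(C_c^\infty(N;U))$ is finite dimensional.

The $C^j$-closure of $C_c^\infty(N;U)$ in $I(\tau,\lambda)$ contains all sections whose $j$-jet vanishes at the point $P$, so it has finite codimension. Hence $W_0$ is finite dimensional. The space $QW_0$ is then a finite dimensional unitary representation of $A$ whose coefficients tend to zero, so $QW_0=0$.

\medskip\noindent\textbf{Step II.} \emph{For $x,x'\in W_0$ and $\varphi\in C_0(Y)$ we have $\langle\zeta(\varphi)x,x'\rangle=\langle x,x'\rangle\int_Y\varphi$.}

Let $(x_i)$ be an orthonormal basis of $W_0$. The functional $\varphi\mapsto\sum_i\langle\zeta(\varphi)x_i,x_i\rangle$ is a finite $P$-invariant measure on $Y$. Every such measure is $G$-invariant (see \cite{Mo}), so it is a multiple of Haar measure. The complex measure $\varphi\mapsto\langle\zeta(\varphi)x,x'\rangle$ is dominated by a multiple of it, and thus has a bounded density. The density is $N$-invariant by Step I, so it is constant. The constant is the total mass $\langle x,x'\rangle$.

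\medskip
By \eqref{eq:L}, the functions $Tf$ and $Tf'$ take values in $W_0$. Step II now gives
\[
\int_Y\varphi\,\{Tf,Tf'\}=\int_K\big\langle\zeta(R(k)^{-1}\varphi)Tf(k),Tf'(k)\big\rangle\,dk=\langle Tf,Tf'\rangle\int_Y\varphi
\]
for all $\varphi\in C_0(Y)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:frobenius}]
Compose a given element of $\Hom_G(\sigma,\Ind\pi)$ with the map of Theorem~\ref{thm:langlands}. Apply Proposition~\ref{prop:nontemp} if $p(\sigma)>2$ and Proposition~\ref{prop:temp} if $p(\sigma)=2$. By Lemma~\ref{lem:criterion}, the given element is $\widehat S$ for a multiple $S$ of an isometry. Since $S\mapsto\widehat S$ is injective, both assertions follow.
\end{proof}

\section{The cohomology of lattices}\label{sec:cohom}

We now deduce Theorems \ref{intro:shalom}, \ref{intro:higher} and \ref{intro:mostow}, starting with uniform lattices.

\begin{proof}[Proof of Theorem~\ref{intro:higher}]
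The Shapiro lemma \cite{Bl} gives $\barH^q(\Gamma;\pi)\cong\barH^q(G;\Ind\pi)$. Discrete series have cohomology only in the middle degree \cite{BW}, so Theorem~\ref{intro:frobenius} applies to each non-trivial $\sigma\in\coh{q}$. For the trivial representation its conclusion is obvious. The formula now follows from Theorem~\ref{thm:BGGS}(1).

For the second claim, take $\pi'$ as in Theorem~\ref{thm:BGGS}(3). It satisfies the same temperedness hypothesis as $\pi$. By the formula and Theorem~\ref{intro:frobenius}, it contains $\sigma|_\Gamma$ for some $\sigma\in\coh{q}$.
\end{proof}

\subsection{First cohomology}
Let $\Gamma$ be any lattice and let $B\colon G\to\Ind\pi$ be a continuous cocycle. We have $H^1(G;L^2_{\mathrm{loc}}(G;V))=0$ by \cite{Bl}. So there is $F\in L^2_{\mathrm{loc}}(G;V)$, unique up to an additive constant, with $B(h)=R(h)F-F$. The function $F(\gamma g)-\pi(\gamma)F(g)$ is right invariant, and therefore
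\begin{equation}\label{eq:equiv}
F(\gamma g)=\pi(\gamma)F(g)+b(\gamma)
\end{equation}
for a cocycle $b\colon\Gamma\to V$. This defines a linear map
\[
\iota\colon H^1(G;\Ind\pi)\to H^1(\Gamma;\pi),\qquad[B]\mapsto[b].
\]
If $S\in\Hom_\Gamma(\sigma,\pi)$ and $b_\sigma$ is a cocycle of $G$ in $\sigma$, then $F=S\circ b_\sigma$ shows that
\begin{equation}\label{eq:iota}
\iota[\widehat S\circ b_\sigma]=[S\circ b_\sigma|_\Gamma].
\end{equation}

\begin{lemma}\label{lem:shapiro}
Under the hypotheses of Theorem~\ref{intro:shalom}, the map $\iota$ is bijective.
\end{lemma}

\begin{proof}
Suppose that $\iota[B]=0$. After adding a constant to $F$ we have $b=0$, so $\|F(\cdot)\|$ is a function on $Y$. Its truncations $\phi_j=\min(\|F(\cdot)\|,j)$ satisfy $\|R(h)\phi_j-\phi_j\|_{L^2}\le\|B(h)\|$. Since $L^2_0(Y)$ has a spectral gap, the variances of the $\phi_j$ are bounded. Their medians are bounded as well, and hence so are their $L^2$-norms. Thus $F\in\Ind\pi$ and $[B]=0$.

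For surjectivity we need, for each cocycle $b$, a solution $F$ of \eqref{eq:equiv} such that $R(h)F-F$ is square integrable over $Y$, locally uniformly in $h$. If $\Gamma$ is uniform, put $F(\gamma x)=b(\gamma)$ for $x$ in a bounded fundamental domain. If $\Gamma$ is non-uniform and $\delta>2$, the same formula works for a suitable fundamental domain, by Shalom's square integrability theorem \cite[\S3]{Sh}.

In the remaining case $\Gamma$ is non-uniform and $X$ is hyperbolic $3$-space. Proposition~\ref{prop:cusp} below gives an equivariant map $F\colon X\to V$ of finite energy. Regard it as a function on $G$. Integrating $dF$ along geodesics gives $\|R(h)F-F\|\le C\,d(o,ho)\,\|dF\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:shalom}]
Let $k\in C_c(G)$ be a probability density. Since $G$ is connected and non-amenable, $\|R(k)\|_q<1$ for $1<q<\infty$. By Lemma~\ref{lem:transfer}, $\Ind\pi$ does not weakly contain the trivial representation. Parts (1) and (2) of Theorem~\ref{thm:BGGS} give
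\[
H^1(G;\Ind\pi)\cong\bigoplus_{\sigma\in\coh{1}}\Hom_G(\sigma,\Ind\pi)\otimes H^1(G;\sigma).
\]
Each $\sigma$ in this sum has $p(\sigma)=\delta$, so Theorem~\ref{intro:frobenius} identifies $\Hom_G(\sigma,\Ind\pi)$ with $\Hom_\Gamma(\sigma,\pi)$. The first claim follows from Lemma~\ref{lem:shapiro} and \eqref{eq:iota}.

If $H^1(\Gamma;\pi)\neq0$, then some $\Hom_\Gamma(\sigma,\pi)$ is non-zero, and so contains an isometry. If $\pi$ is irreducible, this isometry is onto.
\end{proof}

\subsection{Mostow rigidity}
\begin{proof}[Proof of Theorem~\ref{intro:mostow}]
For $\sigma\in\coh{1}$, choose a cocycle $b_\sigma$ which vanishes on $K$ and spans $H^1(G;\sigma)$. View it as an equivariant map on $X$. Its Laplacian at $o$ is a $K$-fixed vector, so it is harmonic. Hence the radial function $\|b_\sigma\|^2$ has constant positive Laplacian. It follows that $\|b_\sigma(g)\|^2/d(o,go)$ tends to a positive limit as $g\to\infty$. Let $\sigma'$ and $b'$ be a representation and a cocycle of this kind for $G'$.

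The $K$-finite coefficients of $\sigma'$ are $O(e^{-(1-\varepsilon)d(o,go)})$ for every $\varepsilon>0$. By the assumption on the critical exponent, $\sigma'\circ\varrho$ is strongly $L^\delta$. By Theorem~\ref{intro:shalom}, the cocycle $b'\circ\varrho$ differs from some $\sum_\sigma S_\sigma\circ b_\sigma|_\Gamma$ by a bounded function. Each $S_\sigma$ is a multiple of an isometry. Their ranges are orthogonal, because the representations $\sigma|_\Gamma$ are irreducible and inequivalent \cite{CS}. Evaluate the squared norms at $\gamma^j$, divide by $j$, and let $j\to\infty$. We find a constant $c$ such that the translation lengths satisfy
\[
\ell(\varrho(\gamma))=c\,\ell(\gamma)\qquad(\gamma\in\Gamma).
\]

We finish as in Dal'Bo--Kim \cite{DK}. The Jordan projections of the graph of $\varrho$ lie on a line. By Benoist's theorem \cite{Be}, the limit cone of a Zariski dense subgroup has non-empty interior, so the graph is not Zariski dense in $G\times G'$. Its Zariski closure projects onto both factors, which are simple and adjoint. By Goursat's lemma it is the graph of an isomorphism.
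\end{proof}

\begin{remark}
The exponent $\delta$ in Theorem~\ref{intro:shalom} cannot be increased in general. Suppose that a uniform lattice in $\SO^\circ(n,1)$ admits bending deformations into $\SO^\circ(n+1,1)$ \cite{JM}. Small bendings are faithful, discrete and Zariski dense, and their critical exponents are arbitrarily close to $\delta$. By the proof above, the conclusion of Theorem~\ref{intro:shalom} fails for the associated representations $\sigma'\circ\varrho$.
\end{remark}

\section{Non-uniform lattices in $\PSL_2(\C)$}\label{sec:cusp}

In this section $X$ is hyperbolic $3$-space. Here the energy of an equivariant map may diverge in the cusps, and for general coefficients a cocycle cannot be induced to $L^2$. We use the boundary realization once more to rule this out. This completes the proof of Lemma~\ref{lem:shapiro}.

\begin{proposition}\label{prop:cusp}
Let $\Gamma$ be a non-uniform lattice in a rank-$1$ group locally isomorphic to $\PSL_2(\C)$. Let $(\pi,V)$ be strongly $L^2$ and let $b\colon\Gamma\to V$ be a cocycle. Then there is a smooth map $F\colon X\to V$ with $F(\gamma x)=\pi(\gamma)F(x)+b(\gamma)$ and $\int_{\Gamma\backslash X}|dF|^2<\infty$.
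\end{proposition}

\begin{proof}
By averaging over cosets, it is enough to treat a torsion-free subgroup of finite index. So we assume that $\Gamma\backslash X$ is a manifold, whose cusps are then tori. In upper half-space coordinates $(x,y)\in\R^2\times\R_{>0}$, the volume element is $y^{-3}dx\,dy$ and the Laplacian is
\[
\Delta=y^2(\Delta_x+\partial_y^2)-y\partial_y .
\]
We write $\nabla$ for the Euclidean gradient and $\nabla_x$ for its horizontal part. Each cusp has the form $\Lambda\backslash\{y\ge1\}$ for a lattice $\Lambda<\R^2$. Let $\Omega_L\subseteq\Gamma\backslash X$ be the compact set obtained by cutting all cusps at $y=e^L$.

\medskip\noindent\textbf{Step I.} \emph{There is an equivariant harmonic map $F$ with $\int_{\Omega_L}|dF|^2=o(L)$.}

Take any smooth equivariant map $F_1$. In a given cusp put $f(x)=F_1(x,1)$. The derivatives $\partial_1f$ and $\partial_2f$ are vectors in the unitary representation $\Ind_\Lambda^{\R^2}(\pi|_\Lambda)$. Let $\mu$ be the sum of their spectral measures, a finite measure on $\R^2$. The matrix coefficients of $\pi$ vanish at infinity, so $V^\Lambda=0$, and hence $\mu(\{0\})=0$.

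Define $F_0(\cdot,y)=e^{y^2\Delta_x}f$ by convolution with the heat kernel. This converges, since $f$ grows at most linearly, and it is $\Lambda$-equivariant. We have
\[
\partial_yF_0=2y\Delta_xF_0,\qquad\Delta F_0=y^2\Delta_xF_0+4y^4\Delta_x^2F_0 .
\]
By the spectral theorem, the $L^2$-norms over $\Lambda\backslash\R^2$ satisfy
\begin{align*}
\|\nabla F_0(\cdot,y)\|^2&\le C\int e^{-y^2|\omega|^2}d\mu(\omega),\\
\|\Delta F_0(\cdot,y)\|^2&\le Cy^4\int|\omega|^2e^{-y^2|\omega|^2}d\mu(\omega).
\end{align*}
The first bound tends to $0$ as $y\to\infty$. So the energy of $F_0$ below height $e^L$, which is $\int_1^{e^L}\|\nabla F_0(\cdot,y)\|^2\,dy/y$, is $o(L)$. The second bound is integrable against $y^{-3}dy$, so $\Delta F_0$ is square integrable over the cusp.

Interpolate between $F_1$ and $F_0$ over $1\le y\le2$ in each cusp. This gives a global equivariant map, still denoted $F_0$, with the same two properties. Since $\pi$ is weakly contained in the regular representation, $-\Delta\ge1$ on square integrable $\pi$-equivariant functions. So there is such a function $u$ with $\Delta u=\Delta F_0$, and it has finite energy. Put $F=F_0-u$.

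\medskip\noindent\textbf{Step II.} \emph{A Bochner formula on the boundary.}

By Lemma~\ref{lem:boundary}, $V$ embeds in a direct integral $\int^\oplus_{\partial X}V_z\,d\nu(z)$ which diagonalizes $\theta$. For almost every $z$, the component $F_z\colon X\to V_z$ is locally square integrable and weakly harmonic, hence smooth and harmonic. Using half-space coordinates in which $z=\infty$, put
\[
e_z=y^2|\nabla_xF_z|^2,\quad v_z=y^2|\partial_yF_z|^2,\quad r_z=y^4|\nabla\nabla_xF_z|^2,\quad Z_z=y\partial_y .
\]
These do not depend on the choice of such coordinates. Let $e$, $v$, $r$ and $J$ be the integrals against $d\nu(z)$ of $e_z$, $v_z$, $r_z$ and $e_zZ_z$. By the covariance of $\theta$ they are $\Gamma$-invariant. Moreover $e+v=|dF|^2$ and $|J|\le e$.

Horizontal translations are isometries, so $\nabla_xF_z$ is harmonic. This gives $y^2\Delta(y^{-2}e_z)=2r_z$. Since $\Delta y^{-2}=8y^{-2}$ and $\operatorname{div}Z_z=-2$, we may rewrite it as $2r_z=\Delta e_z-4\operatorname{div}(e_zZ_z)$. Integrating over $z$, we obtain the identity
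\begin{equation}\label{eq:bochner}
2r=\Delta e-4\operatorname{div}J
\end{equation}
of distributions on $\Gamma\backslash X$.

\medskip\noindent\textbf{Step III.} \emph{The energy density of $F$ is constant.}

For $L\ge 1$ choose a smooth function $0\le\psi_L\le1$ which equals $1$ on $\Omega_L$, vanishes outside $\Omega_{2L}$, and satisfies $|d\psi_L|+|\Delta\psi_L|\le C/L$. A fixed function of $(\log y)/L$ in each cusp will do. By \eqref{eq:bochner} and Step I,
\[
2\int\psi_L\,r=\int\big(e\,\Delta\psi_L+4\,d\psi_L(J)\big)\le\frac{C'}{L}\int_{\Omega_{2L}}|dF|^2\longrightarrow0 .
\]
Hence $r=0$, and $\nabla_xF_z$ is constant for almost every $z$. A harmonic function of $y$ alone is a combination of $1$ and $y^2$. So $F_z$ is the sum of an affine function of $x$ and a multiple of $y^2$. Consequently $e_z$ is a multiple of $y^2$ and $v_z$ is a multiple of $y^4$, which gives
\[
\Delta e=0,\qquad\Delta v=8v .
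\]
The same estimate as before yields $8\int\psi_Lv=\int v\,\Delta\psi_L\to0$, so $v=0$. Thus $|dF|^2=e$ is a non-negative harmonic function on a complete manifold of finite volume. It is therefore constant, and $F$ has finite energy.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGGS} U.~Bader, M.~Glasner, Y.~Gorfine and R.~Sauer, \emph{On the unitary cohomology of semisimple groups}, arXiv:2609.08652.
\bibitem{BM} U.~Bader and R.~Muchnik, \emph{Boundary unitary representations---irreducibility and rigidity}, J. Mod. Dyn. \textbf{5} (2011).
\bibitem{Be} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. \textbf{7} (1997).
\bibitem{BiS} C.~Bishop and T.~Steger, \emph{Representation theoretic rigidity in $\PSL(2,\R)$}, Acta Math. \textbf{170} (1993).
\bibitem{Bl} P.~Blanc, \emph{Sur la cohomologie continue des groupes localement compacts}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979).
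\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{Bo} M.~Bourdon, \emph{Sur le birapport au bord des $\mathrm{CAT}(-1)$-espaces}, Publ. Math. IH\'ES \textbf{83} (1996).
\bibitem{Co} M.~Cowling, \emph{Herz's ``principe de majoration'' and the Kunze--Stein phenomenon}, CMS Conf. Proc. \textbf{21}, 1997.
\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).
\bibitem{CS} M.~Cowling and T.~Steger, \emph{The irreducibility of restrictions of unitary representations to lattices}, J. Reine Angew. Math. \textbf{420} (1991).
\bibitem{DK} F.~Dal'Bo and I.~Kim, \emph{A criterion of conjugacy for Zariski dense subgroups}, C. R. Acad. Sci. Paris S\'er. I \textbf{330} (2000).
\bibitem{DM} J.~Dixmier and P.~Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. \textbf{102} (1978).
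\bibitem{HKS} W.~Hebisch, M.~G. Kuhn and T.~Steger, \emph{Free group representations: duplicity on the boundary}, Trans. Amer. Math. Soc. \textbf{375} (2022).
\bibitem{JM} D.~Johnson and J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem{Kn} A.~Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.
\bibitem{Mo} S.~Mozes, \emph{Epimorphic subgroups and invariant measures}, Ergodic Theory Dynam. Systems \textbf{15} (1995).
\bibitem{SW} E.~Samei and M.~Wiersma, \emph{Exotic $C^*$-algebras of geometric groups}, J. Funct. Anal. \textbf{286} (2024).
\bibitem{Sh} Y.~Shalom, \emph{Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group}, Ann. of Math. \textbf{152} (2000), 113--182; arXiv:math/0007204.
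\bibitem{Ta} M.~Takesaki, \emph{Covariant representations of $C^*$-algebras and their locally compact automorphism groups}, Acta Math. \textbf{119} (1967).
\bibitem{Wa} N.~Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\end{thebibliography}

\end{document}
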